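# Exact exponents for random walk on the trace of a critical branching random walk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectral dimension and the displacement exponent of simple random walk on the trace of a critical branching random walk in $\mathbb Z^d$ conditioned to survive. The result covers every $d\ge5$ and every offspring law with an exponential moment. The spectral dimension is $8/(d-2)$ for $5\le d\le 8$ and $4/3$ for $d\ge8$. The trace is transient for $d=5$ and recurrent for $d\ge6$. The proof finds, inside any such branching random walk, a spanning tree with a resampling property like the one Lyons, Peres and Sun found for uniform spanning forests. We also prove their conjecture that wired resampling preserves the wired spanning forest on every graph.

## 1. Results

Let $\mu$ be an offspring law with mean one, $\mu(1)<1$, and a finite exponential moment. *Kesten's tree* is the $\mu$-Galton–Watson tree conditioned to survive. It has an infinite spine whose vertices have size-biased offspring. One child continues the spine, and the others start independent Galton–Watson trees.

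Place the root at $0\in\mathbb Z^d$ and give the edges independent simple random walk steps. The **trace** is the graph of visited sites and traversed edges. The **induced range** is the subgraph of $\mathbb Z^d$ induced by the visited sites. Both have unit conductances.

Write $|z|$ for the sup norm, $B_R=\{z:|z|\le R\}$, and
$$\beta=\min\{d-2,\,6\}.$$

**Theorem 1.** Let $d\ge5$, let $\Gamma$ be the trace or the induced range, and let $X$ be simple random walk on $\Gamma$ started at $0$. Almost surely:

- (a) $P_0(X_{2t}=0)=t^{-4/\beta+o(1)}$;
- (b) $\max_{s\le t}|X_s|=t^{1/\beta+o(1)}$;
- (c) $\Gamma$ is transient if $d=5$ and recurrent if $d\ge6$;
- (d) if $d\ge6$, then $R_{\rm eff}(0,\Gamma\setminus B_R)=R^{\beta-4+o(1)}$.

| $d$ | 5 | 6 | 7 | $\ge8$ |
|---|---|---|---|---|
| spectral dimension | $8/3$ | $2$ | $8/5$ | $4/3$ |
| displacement exponent | $1/3$ | $1/4$ | $1/5$ | $1/6$ |

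For a spanning forest $F$ of a graph, let $\overline F$ be the union of the subgraphs induced by its components. Our second result was conjectured in [LPS, §1].

**Theorem 2.** Let $F$ be the wired spanning forest of any infinite, connected, locally finite graph $G$. Almost surely, the free and wired spanning forest measures agree on every component of $\overline F$. Consequently $\mathsf{WSF}(\overline F)=\mathsf{WSF}(G)$.

### Previous work

Lyons, Peres and Sun [LPS] proved that, given $\overline F$, the forest $F$ is the *free* spanning forest of $\overline F$. They obtained Theorem 2 when all trees are one-ended. They also showed that the induced components in $\mathbb Z^d$ are recurrent for $d\ge8$. Li, Liu and Peres [LLP] recently proved the analogues of (a), (c) and (d) for these induced components, with sharper error terms. Their proof starts from the resampling theorem of [LPS].

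Kesten's tree itself has spectral dimension $4/3$ [K, BK]. Ben Arous, Cabezas and Fribergh [BCF] found the scaling limit of the walk on the trace of a large critical branching random walk for $d>14$. Below dimension eight the trace has cycles on all scales. To my knowledge, neither the exponents nor recurrence were known for $d=5,6,7$. Resistance growth for $d=8$ is raised as a problem in [Ba].

For the related space-time trace, Járai and Nachmias [JN] showed that the mean-field resistance exponent fails in low dimensions, without determining its value. We do not treat that graph.

### Method

A branching random walk is not a uniform spanning tree of its trace. The main new step, in Section 3, is to identify small subtrees, called links, that can be cut out and reinserted at other self-contacts without changing $\Gamma$. The links form a spanning tree of a network comparable to $\Gamma$. This tree satisfies exactly the exchange identity of a weighted spanning tree, whatever the offspring law.

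Section 4 turns that identity into a Parseval formula, which is a Hilbert space form of the reciprocal-cut formula used in [LLP]. The shell count in Lemma 9 and the mass-transport confinement argument also have counterparts there. The proof of Theorem 2, in Section 7, is independent of the rest. Its logarithmic cutoff is in the spirit of [BGL].

### Conventions

Constants may depend on $d$ and $\mu$. A sequence of events is *negligible* if its probabilities decay faster than every power of the parameter. Diameters are measured in $\mathbb Z^d$.

We write $\mathsf P$, $\mathsf p_s$ and $\mathsf g$ for the transition operator, kernel and Green function of simple random walk on $\mathbb Z^d$. The Dirichlet form of a network $H$, summed over unoriented edges, is $\mathcal E_H$. We fix one of the two choices of $\Gamma$ and put $\Gamma_R=\Gamma\cap B_R$.

## 2. The stationary tree

Join the root $o=v_0$ of a Galton–Watson tree to the root $v_1$ of an independent Kesten tree with spine $v_1,v_2,\dots$. Call the result $T$ and its vertices *particles*. Embed $T$ by a map $\pi$ with $\pi o=0$ and independent simple random walk steps.

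Independently, give each half-edge a uniform *colour* in $\{\text{black},\text{in},\text{out}\}$ and an exponential *length* of mean one. Let $\mathbb P$ be the resulting law.

Deleting the edges $v_iv_{i+1}$ leaves finite *bushes*, indexed by $i\ge0$. Let $W_k$ be the union of bushes $0,\dots,k$. Given the random walk $(\pi v_i)$, the bushes are independent, and bush $i$ has on average at most $C\mathsf g(z-\pi v_i)$ particles at $z$. Let $V_R$ be the number of particles in $B_R$.

**Lemma 3.** For $R\ge1$:

1. $\mathbb EV_R^j\le C_jR^{4j}$ for every $j$.
2. A given bush has diameter at least $R$ with probability at most $R^{-2+o(1)}$.
3. For each $\eta>0$, the event $\{V_R<R^{4-\eta}\}$ is negligible.

*Proof.* (1) Let $\phi(z)=(1+|z|/R)^{-d-1}$. Then $\mathsf g\phi\le CR^2(1+|z|/R)^{2-d}$. Since $d\ge5$, it follows that $(\mathsf g\phi)^2\le CR^4\phi$ and $\mathsf g\mathsf g\phi\le CR^4$. Put $\theta=cR^{-4}$, with $c$ small, and $\bar u=3\theta\,\mathsf g\phi$.

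Let $\psi$ be the generating function of $\mu$. For a Galton–Watson tree started at $z$, let $1+u_j(z)$ be the mean of $\exp(\theta\sum_x\phi(\pi x))$, where the sum runs over the first $j$ generations. We have $u_0=0$. If $u_j\le\bar u$, then
$$1+u_{j+1}=e^{\theta\phi}\psi(1+\mathsf Pu_j)\le1+\mathsf P\bar u+C\bar u^2+2\theta\phi\le1+\bar u .$$
So $u_j\le\bar u$ for all $j$.

For a bush with $i\ge1$, the corresponding mean is at most $e^{\theta\phi}\psi'(1+\mathsf P\bar u)\le e^{C\bar u}$. As $\sup\mathsf g(C\bar u)\le1/2$, Khasminskii's lemma gives
$$\mathbb E\exp\Big(\theta\sum_{x\in T}\phi(\pi x)\Big)\le\mathbb E\exp\Big(\sum_iC\bar u(\pi v_i)\Big)\le2 .$$

(2) and (3). The mean number of particles within tree distance $2n$ of $o$ is $O(n^2)$. By Hoeffding's inequality they all lie in $B_{n^{1/2+\eta}}$ outside a negligible event. The same holds within any one bush, seen from its root.

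Classically, a bush has height at least $n$ with probability at most $C/n$. This gives (2). It has at least $j$ particles with probability at least $cj^{-1/2}$. So, for large $n$, each bush has probability at least $cn^{\eta-1}$ of having height at most $n$ and at least $n^{2-2\eta}$ particles. Outside a negligible event one of the first $n$ bushes does so, which gives (3). ∎

### Measures on unrooted trees

The tree $(T,o)$ is the local limit of large conditioned Galton–Watson trees seen from a uniform vertex [A]. It therefore satisfies the mass-transport principle, also with its independent steps and marks [AL]. Hence there is a translation-invariant $\sigma$-finite measure $\mathsf M$ on unrooted, embedded, marked trees such that
$$\int\sum_{x:\pi x=z}\Phi(T,x)\,d\mathsf M=\mathbb E\,\Phi(z+T,o).\tag{1}$$
Explicitly, on trees visiting $z$, the measure $\mathsf M$ is the law of $z+T$ weighted by $1/V_0$. Mass transport shows that these definitions are consistent and satisfy (1).

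Now join two independent Galton–Watson trees by an edge. A given plane tree with a distinguished oriented edge arises with probability $\prod_x\mu(\deg x-1)$, whichever edge is distinguished. So there is a translation-invariant measure $\mathsf N$ on finite, unrooted, embedded, marked trees such that, for $z\sim z'$,
$$\int\sum_{\text{edges }(x,y)\text{ over }(z,z')}\Phi(A,x,y)\,d\mathsf N=E\,\Phi(A_{z,z'}).\tag{2}$$
Here $A_{z,z'}$ consists of independent branching random walks from $z$ and $z'$, joined by the distinguished edge.

By (1), $\mathsf M(T\text{ meets }D)\le|D|$ for every set $D$. For boxes there is a better bound. A tree meeting $B_s$ either has $s^{4-\eta}$ particles in $B_{2s}$, or has a particle in $B_s$ with fewer than $s^{4-\eta}$ particles within distance $s$. Markov's inequality, (1) and Lemma 3(3) give
$$\mathsf M(T\text{ meets }B_s)\le s^{d-4+o(1)}.\tag{3}$$

From now on $\Gamma$ is built from $T$. Let $\mathbf P$ be the probability measure proportional to $V_0^{-1}\mathbb P$. Then $\mathbf P\le C\mathbb P$, and under $\mathbf P$ the unrooted tree has law $\mathsf M(\,\cdot\mid0\in\Gamma)$. For translation-invariant $\Phi\ge0$,
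$$\mathbf E\sum_{z\in\Gamma}\Phi(T,0,z)=\mathbf E\sum_{z\in\Gamma}\Phi(T,z,0).\tag{4}$$

Fix $\eta>0$. By (1), Lemma 3 and a union bound, the following hold outside a negligible event. Every site of $B_R$ carries at most $R^\eta$ particles. The half-edges of the edges incident to these particles have total length at most $R^\eta$. Finally,
$$R^{4-\eta}\le|\Gamma_R|\le R^{4+\eta}.\tag{5}$$

**It suffices to prove Theorem 1 under $\mathbf P$.** By translation invariance it then holds $\mathsf M$-almost everywhere, and so $\mathbb P$-almost surely, with any site of $\Gamma$ as the origin. Condition $\mathbb P$ on the event that $o$ is a leaf and $\pi v_2=\pi o$. This event has positive probability and is independent of the embedded Kesten tree seen from $v_1$. On it, the two trees have the same trace.

## 3. The hidden spanning tree

### Links

Fix $b\ge2$ with $\mu(b)>0$, and note that $\mu(0)>0$.

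Let $\mathsf e,\mathsf e'$ be lattice edges. A pair of endpoints $z\in\mathsf e$, $z'\in\mathsf e'$ is *admissible* if $z\sim z'$ and, when $\Gamma$ is the trace, $\{z,z'\}$ equals $\mathsf e$ or $\mathsf e'$.

In an embedded marked forest, call an edge *black* if both its halves are black. A **link** is a component of the black edges of the following form.

- It consists of a path $p,q,q',p'$ of vertices of degree $b+1$, together with leaves of the forest attached to that path.
- Each of $p,q,q',p'$ has exactly one half-edge outside the link. Those at $p$ and $q$ are coloured in and out, in either order. The same holds at $p'$ and $q'$.
- All edges at $p$ or $q$, other than $qq'$, lie over one lattice edge $\mathsf e$. Likewise, those at $p'$ or $q'$ lie over one lattice edge $\mathsf e'$. The pair $(\pi q,\pi q')$ is admissible.

```
   anchor ---[in] p ---- q  [out]---      over e
                         |
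   anchor ---[in] p'---- q' [out]---      over e'     (leaves omitted)
```

Distinct links are vertex-disjoint. The *central edge* $qq'$ splits a link into two *ends*. The *anchor* of an end is the half-edge facing its in half-edge.

To **remove** a link, do the following for each of its ends. Delete the end, join its anchor to the half-edge that faced its out half-edge, and add the length of the out half-edge to that of the anchor. The new edge lies over the same lattice edge as the deleted end.

Conversely, a link can be **inserted** between two trees. A *position* consists of:

- an anchor in each tree;
- a point dividing the length of each anchor;
- an admissible pair for the two lattice edges under the anchors.

We equip positions with the product of counting and Lebesgue measures. A position determines the link except for the lengths of its black and in half-edges. We take these to be fresh exponential variables.

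### Free links and pieces

For a forest $F$, let $F^-$ be the result of removing all its links, ignoring lengths. This is well defined for the forests we use, because almost surely every infinite path contains a vertex with no black half-edge.

The forest $F^-$ may contain new links. Call an edge of $F^-$ **good** if it is not an edge of a link of $F^-$. Define the **open** half-edges of $F$ recursively:

- Both halves of a good edge $e$ are open, and they *belong to* $e$.
- If the anchor of an end is open and belongs to $e$, then the out half-edge of that end is also open and belongs to $e$.

Let $\Lambda_e$ be the total length of the open half-edges belonging to $e$. There are at least two of them.

A link is **free** if both its anchors are open. The **pieces** of $F$ are the components left after deleting the central edges of the free links. The **skeleton** $K(F)$ records the good edges, the lattice edges under them, the numbers $\Lambda_e$, and the partition of the good edges into pieces.

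**Lemma 4.** Let $F'$ be obtained from $F$ by inserting a link $g$ between two trees. Then $g$ is free in $F'$ if and only if both its anchors are open in $F$. In that case $K(F')=K(F)$.

*Proof.* Insertion subdivides two *host* edges and changes no colour or direction at an old vertex. Links are vertex-disjoint, so the links of $F'$ are $g$ and those links of $F$ that contain no host edge.

Suppose first that a host edge lies in a link $g_0$ of $F$. The corresponding anchor is not open in $F$. The vertices of $g_0$ lie in no link of $F'$, and $g_0$ reappears as a link of $(F')^-$. So that anchor is not open in $F'$ either.

Otherwise $(F')^-=F^-$. Whether an anchor is open is decided by following anchors backwards, away from the inserted end. The answer is therefore the same in $F$ and $F'$.

Now suppose both anchors are open. Neither is the in half-edge of an end. Each new out half-edge is open and faces the half-edge that its anchor faced before. So no old half-edge changes status, and the same old links are free. The length of each anchor is shared with a new out half-edge, so every $\Lambda_e$ is unchanged. Each end of $g$ joins the piece of its anchor. ∎

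Every end lies over the same lattice edge as an edge of $F^-$ in its piece. Every end of a link of $F^-$ is incident to a non-black, hence good, edge over the same lattice edge. Together with the definition of admissibility, this gives three facts.

- **(G1)** If a piece visits $z$, it contains a good edge with an endpoint at $z$.
- **(G2)** If $\{z,z'\}$ is an edge of $\Gamma$ and $e$ is a good edge at $z$, there is a good edge $e'$ at $z'$ for which $(z,z')$ is admissible.
- **(G3)** Every admissible pair for two good edges is an edge of $\Gamma$.

In particular, $K=K(T)$ determines $\Gamma$ and the set of sites visited by each piece.

Let $J_n$ be the set of $k\in[n,2n)$ such that $v_kv_{k+1}$ is the central edge of a free link.

**Lemma 5.** There is $c_1>0$ with $\mathbb P(|J_n|<c_1n)\le Ce^{-cn}$. Almost surely all pieces are finite. For each $\eta>0$, outside a negligible event, all pieces meeting $B_R$ have diameter at most $R^\eta$.

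*Proof.* A link is free if none of its four outside neighbours has a black half-edge. Divide the spine into blocks of four vertices. Independently and with a fixed positive probability, the middle edge of each block is the central edge of such a link. This gives the first claim. It also shows that the first $L$ spine edges include no central edge of a free link with probability at most $Ce^{-cL}$.

Suppose a piece meets $B_R$ and is infinite or has diameter at least $4L$. It contains a path of length $2L$ starting in $B_R$. Since $T$ is one-ended, this path contains $L$ consecutive edges of a ray to infinity. By (1), the event has $\mathsf M$-measure at most $C|B_{R+2L}|e^{-cL}$. ∎

### The exchange identity

Regard $K$ as a locally finite network whose vertices are the pieces, with conductances
$$\kappa(u,v)=\sum_{\text{good }e\subset u}\ \sum_{\text{good }e'\subset v}\Lambda_e\Lambda_{e'}\cdot\#\{\text{admissible pairs for }e,e'\}.$$
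The numbers $\Lambda_e$ are almost surely distinct, so the pieces can be named measurably from $K$.

The free links form a one-ended spanning tree $\mathcal T$ of this network. The *past* of a piece $u$ is the set of pieces whose ray in $\mathcal T$ contains $u$. For a finite set $S$ of pieces, let $\pi S$ be the set of sites it visits, and put $\kappa(S)=\sum_{u\in S,v\notin S}\kappa(u,v)$. Let $\mathcal A(S,u,v)$ be the event that $S$ is the past of $u$ and $v$ is the next piece on the ray of $u$.

**Proposition 6.** There are numbers $m(S)\ge0$, depending translation-equivariantly on $(K,S)$, such that
$$\mathbf P(\mathcal A(S,u,v)\mid K)=\kappa(u,v)\,m(S)\qquad(u\in S,\ v\notin S).\tag{6}$$
Moreover, for every $\Phi\ge0$,
$$\int\sum_Sm(S)\Phi(\pi S)\,d\mathsf M\le C\int\Phi(\pi A)\,\mathsf M(U\text{ visits a neighbour of }\pi A)\,d\mathsf N(A).\tag{7}$$

*Proof.* Removing a link from $T$ leaves a finite tree $A$, an infinite tree $U$ and a position $\omega$. We claim that this operation maps the measure $\mathsf M(dT)\times(\text{counting measure on links})$ to
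$$c_0\,\mathsf N(dA)\,\mathsf M(dU)\,d\omega\tag{8}$$
for a constant $c_0>0$.

Fix the oriented lattice edges under the two anchors and the admissible pair. Also fix which side of the host edge in $U$ is infinite.

Consider first $\mathsf N(dA)\mathsf M(dU)d\omega$. By (1) and (2), this case has mass $1/2d$. The four branches at the two host edges are independent: three are Galton–Watson trees and one is a Kesten tree. The measure $e^{-\lambda}\,d\lambda\,ds$ on $0<s<\lambda$ makes the two parts $s$ and $\lambda-s$ of each anchor independent exponential variables.

Now consider links of $T$. Apply (1) at the link vertex nearest to infinity. Its edge towards infinity has the prescribed direction with probability $1/2d$, and leads to a Kesten tree. Its own Galton–Watson tree begins with the prescribed link with probability
$$c_0=\frac{(b!\,\mu(b))^4\,\mu(0)^{4b-6}}{((b-1)!\,(b-2)!)^2}\;3^{-(8b-2)}\,(2d)^{-4b}.$$
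This number is the same in every case. The other three branches are independent Galton–Watson trees. This proves (8).

Restrict (8) to free links. By Lemma 4, this means restricting to positions with open anchors, and then $K(T)=K(A\sqcup U)$. The positions with open anchors in pieces $u$ and $v$ have measure $\kappa(u,v)$. Let $S_A$ be the set of pieces of $A$. For every $\Psi\ge0$ we obtain
$$\int\sum_{S,u,v}\Psi(K,S,u,v)\mathbf 1_{\mathcal A(S,u,v)}\,d\mathsf M=c_0\iint\sum_{u\in S_A,\,v\notin S_A}\Psi(K,S_A,u,v)\,\kappa(u,v)\,d\mathsf N\,d\mathsf M .$$

The right side is unchanged if $\Psi$ is replaced by its $\kappa$-weighted average over $(u,v)$. So, given $K$ and given that $S$ is a past, the pair $(u,v)$ has law $\kappa(u,v)/\kappa(S)$. Conditioning $\mathsf M$ on $K$ is legitimate, because the events $\{z\in\Gamma\}$ are determined by $K$ and have finite measure.

This gives (6), with $m(S)=\mathsf M(S\text{ is a past}\mid K)/\kappa(S)$. Equivariance follows from the translation invariance of $\mathsf M$. Taking $\Psi=\Phi(\pi S)/\kappa(S)$ gives (7). ∎

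### Comparing $K$ with $\Gamma$

For each $z\in\Gamma$, choose a piece $u_z$ visiting $z$, as a function of $K$. Let $\mathbf E_\lambda$ denote averaging over the lengths alone. The pieces and the open half-edges do not depend on the lengths.

**Lemma 7.**

1. For $f\ge0$ on $\Gamma$, put $\tilde f(u)=\max_{z\in\pi u}f(z)$. For each $\eta>0$, outside a negligible event, every such $f$ supported in $B_t$ satisfies
$$\mathcal E_K(\tilde f)\le t^\eta\,\mathcal E_\Gamma(f),\qquad\sum_z\tilde f(u_z)\le t^\eta\sum_zf(z).$$
2. Let $f$ be a $[0,1]$-valued function on pieces, possibly depending on the lengths. Put $\phi(z)=\max_{u:\,z\in\pi u}\mathbf E_\lambda f(u)$. Then $\mathcal E_\Gamma(\phi)\le\mathbf E_\lambda\mathcal E_K(f)$.

*Proof.* (1) Let $L=t^\delta$, with $\delta$ small. By Lemma 5 and Section 2, we may assume that pieces meeting $B_t$ have diameter at most $L$, and that $\sum_{e\text{ at }z}\Lambda_e\le L$ for all $z\in B_{2t}$. The second inequality follows at once.

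Consider a term of $\mathcal E_K(\tilde f)$ with $\tilde f(u)>\tilde f(v)$ and admissible pair $(z,z')$. Then $u$ meets $B_t$. If $z^*$ maximizes $f$ on $\pi u$, then
$$\tilde f(u)-\tilde f(v)\le f(z^*)-f(z').$$
By (G3), a simple path in $\Gamma\cap(z+B_{L+1})$ joins $z^*$ to $z'$. Apply Cauchy–Schwarz along this path and sum over all terms. This gives $\mathcal E_K(\tilde f)\le CL^{2d+2}\mathcal E_\Gamma(f)$.

(2) Let $\{z,z'\}$ be an edge of $\Gamma$ with $\phi(z)>\phi(z')$, and let $u$ attain $\phi(z)$. Choose $e\subset u$ by (G1), and choose $e'$, in a piece $v$, by (G2). The variables $\Lambda_e$ and $\Lambda_{e'}$ are independent sums of at least two exponentials. Hence $\mathbf E_\lambda(\Lambda_e\Lambda_{e'})^{-1}\le1$, and Cauchy–Schwarz gives
$$(\phi(z)-\phi(z'))^2\le\big(\mathbf E_\lambda[f(u)-f(v)]\big)^2\le\mathbf E_\lambda\big[\Lambda_e\Lambda_{e'}(f(u)-f(v))^2\big].$$
Different edges of $\Gamma$ use different terms of $\mathcal E_K(f)$. ∎

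## 4. A Parseval formula

For a finitely supported function $f$ on pieces, put
$$\hat f(S)=\mathcal E_K(f,\mathbf 1_S)=\sum_{u\in S,\,v\notin S}\kappa(u,v)(f(u)-f(v)).$$
Let $w_R(u)$ be the first piece on the ray of $u$ whose past has diameter greater than $R$. Define
$$\rho_R(z)=\sum_{S:\ z\in\pi S,\ \operatorname{diam}S\le R}m(S),\qquad\gamma_s(z)=\sum_{S:\ z\in\pi S,\ \operatorname{diam}S\ge s}m(S).$$

**Lemma 8.** Let $f$ be finitely supported and determined by $K$. Then
$$f(u)=\sum_{S\ni u}m(S)\hat f(S),\qquad\mathcal E_K(f)=\sum_Sm(S)\hat f(S)^2,\tag{9}$$
$$\big|f(u_z)-\mathbf E[f(w_R(u_z))\mid K]\big|^2\le\rho_R(z)\,\mathcal E_K(f).\tag{10}$$
Suppose also that $f=\mathbf E[\sum_Sa_S\mathbf 1_S\mid K]$, where the $a_S$ are bounded random coefficients that vanish unless $S$ is a past contained in $B_R$. Then
$$\mathcal E_K(f)\le\mathbf E\Big[\sum_Sa_S^2\,\kappa(S)\Bigm|K\Big].\tag{11}$$

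*Proof.* Let $u=x_0,x_1,\dots$ be the ray of $u$, and let $S_k$ be the past of $x_k$. For bounded $\chi$, identity (6) gives
$$\sum_{S\ni u}m(S)\chi(S)\hat f(S)=\mathbf E\Big[\sum_k\chi(S_k)\big(f(x_k)-f(x_{k+1})\big)\Bigm|K\Big].$$
The sums converge absolutely. Indeed, $f$ varies across only finitely many edges, and for a fixed oriented edge $(x,y)$ the events $\mathcal A(S,x,y)$ are disjoint.

With $\chi=1$ the right side telescopes to $f(u)$. Multiply by $\Delta f(u)=\sum_v\kappa(u,v)(f(u)-f(v))$ and sum over $u$. Since $\sum_{u\in S}\Delta f(u)=\hat f(S)$, this completes the proof of (9).

With $\chi(S)=\mathbf 1\{\operatorname{diam}S\le R\}$, Cauchy–Schwarz gives (10).

For (11), write $\mathcal E_K(f)=\mathbf E[\sum_Sa_S\hat f(S)\mid K]$. By (6) and (9),
$$\mathbf E\Big[\sum_{S\text{ a past}}\hat f(S)^2/\kappa(S)\Bigm|K\Big]=\mathcal E_K(f).$$
Cauchy–Schwarz finishes the proof. ∎

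## 5. Two estimates

**Lemma 9.** If $d=5$, then $\mathbf E\gamma_0(0)<\infty$ and $\mathbf E\gamma_s(0)\le s^{-1+o(1)}$. If $d\ge6$, then $\mathbf E\rho_R(0)\le R^{\beta-4+o(1)}$.

*Proof.* By (2) and Lemma 3(2), $\mathsf N(0\in\pi A,\ \operatorname{diam}A\ge s)\le s^{-2+o(1)}$. Combining this with (7) and (3) gives
$$\mathbf E\sum_{S:\ 0\in\pi S,\ s\le\operatorname{diam}S<2s}m(S)\le s^{-2+o(1)}\,s^{d-4+o(1)}=s^{d-6+o(1)}.$$
Every piece has diameter at least one. Summing over dyadic $s$ proves the lemma for $d\le8$.

For $d>8$, use $\mathsf M(U\text{ meets }D)\le|D|$ in (7). Then (2) gives $\mathbf E\rho_R(0)\le C\sum_{z\in B_{R+1}}\mathsf g(z)\le CR^2$. ∎

Fix a small $\varepsilon>0$. For large $n$, put
$$r=n^{1/2-\varepsilon},\qquad R=n^{1/2+\varepsilon}.$$
Let $\mathcal G$ be the event that $\operatorname{diam}W_{2n}\le R$, that $|J_n|\ge c_1n$, and that all particles at $0$ lie in $W_n$. Call a particle *captured* if $\mathcal G$ holds and the particle lies in $W_n$. Let $Z_s$ be the number of uncaptured particles in $B_s$.

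The mean number of particles outside $W_n$ at a given site is at most
$$C\sum_{j>n}\sum_{s\ge j}s^{-d/2}\le Cn^{2-d/2}.$$
Together with Lemmas 3(2) and 5, this gives $\mathbb P(\mathcal G^c)\le n^{-2\varepsilon+o(1)}$. Note that $r^dn^{2-d/2}\le r^4n^{-\varepsilon}$. Using Cauchy–Schwarz and Lemma 3(1) on $\mathcal G^c$, we get
$$\mathbf EZ_0\le n^{-\varepsilon+o(1)},\qquad\mathbf EZ_r\le r^4n^{-\varepsilon+o(1)}.\tag{12}$$

**Lemma 10.** There is a random function $\phi:\Gamma\to[0,1]$, supported in $B_R$, such that
$$\mathbf E\,\mathcal E_\Gamma(\phi)\le n^{2-\beta/2+3\varepsilon+o(1)},\qquad\mathbf E\sum_{z\in\Gamma_s}(1-\phi(z))\le\mathbf EZ_s\quad(s\ge0).$$

*Proof.* For $k\in J_n$, the pieces contained in $W_k$ form a past, which we also call $W_k$. Put
$$F=\frac{\mathbf 1_{\mathcal G}}{|J_n|}\sum_{k\in J_n}\mathbf 1_{W_k},\qquad f=\mathbf E[F\mid K],$$
and define $\phi$ as in Lemma 7(2).

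We have $1-\phi(z)\le\sum_{u:\,z\in\pi u}(1-\mathbf E_\lambda f(u))$. Also $F=1$ on every piece containing a captured particle. The second claim follows.

Let $N_k$ count the pairs of particles $x\in W_k$, $y\notin W_k$ with $|\pi x-\pi y|\le3$. Assign each open half-edge to the endpoint of its tree edge farther from infinity. Central edges of links have no open halves, so
$$\mathbf E_\lambda\,\kappa(W_k)\le CN_k\qquad(k\in J_n).\tag{13}$$

Given $\pi v_i=a$, consider such pairs with $x$ in bush $i$, $\pi x\in B_R$, and $y$ in bush $i+j$. Their mean number is at most
$$C\sum_{z\in B_R}\mathsf g(z-a)\sum_{|z'-z|\le3}\ \sum_{s\ge j}\mathsf p_s(z'-a)\le Cj^{1-d/2}\min\{j,R^2\}.$$
The bound with $j$ follows by summing over all $z\in\mathbb Z^d$ and using Chapman–Kolmogorov. The bound with $R^2$ uses $\mathsf p_s\le Cs^{-d/2}$ and $\sum_{z\in B_R}\mathsf g(z-a)\le CR^2$.

Each such pair is counted in $N_k$ for at most $\min\{j,2n\}$ values of $k<2n$. Therefore
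$$\mathbf E\Big[\mathbf 1_{\mathcal G}\sum_{k<2n}N_k\Big]\le Cn\sum_{j\ge1}j^{1-d/2}\min\{j,R^2\}^2\le nR^{6-\beta+o(1)}.$$
By Lemma 7(2), (11) and (13), $\mathbf E\,\mathcal E_\Gamma(\phi)\le n^{-1}R^{6-\beta+o(1)}$. Since $6-\beta\le3$, the first claim follows. ∎

## 6. Proof of Theorem 1

Put
$$q_s(x,z)=P_x(X_s=z)/\deg z,\qquad q_s=q_s(0,0),\qquad G_t(z)=\sum_{s<t}q_s(0,z).$$
The sequence $q_{2s}$ is nonincreasing. The function $G_t$ is supported in $B_t$, is maximal at $0$, and has sum at most $t$. Its Laplacian is $\mathbf 1_0-P_0(X_t=\cdot)$. Hence, for $a>0$,
$$\mathcal E_\Gamma(G_t\wedge a)\le\mathcal E_\Gamma(G_t\wedge a,G_t)\le a.\tag{14}$$
Cauchy–Schwarz gives
$$P_0(X_t\in B_L)^2\le2d\,|\Gamma_L|\,q_{2t}.\tag{15}$$

In each step below, we obtain an almost sure statement by applying Borel–Cantelli along powers of two, interpolating by monotonicity, and letting $\varepsilon\downarrow0$.

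### Step 1. Upper bound in (a) for $d\ge6$

Put $\bar\rho=n^{\beta/2-2+4\varepsilon}$. By Lemma 9, $\mathbf P(\rho_R(0)>\bar\rho)\le n^{-2\varepsilon+o(1)}$. Let $D$ be the set of $z\in\Gamma_r$ satisfying
$$\rho_R(z)\le\bar\rho,\qquad\mathbf P\big(w_R(u_z)=w_R(u_0)\mid K\big)\ge\tfrac12 .$$
If all particles at $z$ are captured, then $u_z$ and $u_0$ lie in a common past of diameter at most $R$. In that case $w_R(u_z)=w_R(u_0)$. By (4), (12), Lemma 3(1) and Cauchy–Schwarz,
$$\mathbf E|\Gamma_r\setminus D|\le\mathbf E\big[|\Gamma_r|;\ \rho_R(0)>\bar\rho\big]+2\,\mathbf EZ_r\le r^4n^{-\varepsilon+o(1)}.$$
Using (5), with probability at least $1-n^{-\varepsilon/2+o(1)}$ we have both $\rho_R(0)\le\bar\rho$ and $|D|\ge n^{2-5\varepsilon}$.

Take $t=\lceil n^{\beta/2}\rceil$, $f=G_t$ and $g=f(0)$. Then $0\le\tilde f\le g=\tilde f(u_0)$. By Lemma 7(1) and (14), outside a negligible event,
$$\mathcal E_K(\tilde f)\le n^\varepsilon g,\qquad\sum_z\tilde f(u_z)\le n^\varepsilon t.$$
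For $z\in D$, apply (10) at $0$ and at $z$ to get
$$g\le\tilde f(u_z)+g/2+2\sqrt{n^\varepsilon\bar\rho\,g}.$$
This implies $g\le4\tilde f(u_z)+16n^\varepsilon\bar\rho$. Averaging over $D$ gives $g\le Cn^{\beta/2-2+6\varepsilon}$. Since $q_{2t}\le2g/t$, we conclude that $q_{2t}\le t^{-4/\beta+o(1)}$ almost surely.

### Step 2. Upper bound in (a) for $d=5$

Call $z\in\Gamma$ *$M$-regular* if, for all $s\ge0$,
$$\gamma_s(z)\le M(1+s)^{\varepsilon-1},\qquad|\Gamma\cap(z+B_s)|\le M(1+s)^{4+\varepsilon}.$$
By Lemma 9 and (5), the origin is almost surely $M$-regular for some $M$. Fix $M$ and put $\alpha=(1-\varepsilon)/(4+\varepsilon)$.

Let $D$ be a finite set of regular sites. Ordering its points by distance from each $z\in D$ gives
$$\sum_{z,z'\in D}\gamma_{|z-z'|}(z)\le C_M|D|^{2-\alpha}.$$
Take $D=\{z\text{ regular}:G_t(z)\ge a\}$ and $f=G_t\wedge a$. By (9) and Cauchy–Schwarz,
$$a^2|D|^2\le\Big(\sum_{z\in D}\tilde f(u_z)\Big)^2\le\mathcal E_K(\tilde f)\sum_Sm(S)\,|D\cap\pi S|^2\le C_M\,\mathcal E_K(\tilde f)\,|D|^{2-\alpha}.$$
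By Lemma 7(1) and (14), outside a negligible event, $|D|\le(C_Mt^\varepsilon/a)^{1/\alpha}$ for every $a>0$.

The sites with $G_t\le t^{-1/3}$ contribute at most $t^{2/3}$ to $\sum_zG_t(z)^2$. For the other regular sites, sum the bound on $|D|$ over dyadic levels, using $1/\alpha=4+O(\varepsilon)$. This gives
$$\sum_{z\text{ regular}}G_t(z)^2\le C_Mt^{2/3+C\varepsilon}.$$
The sum never exceeds $t^2$, so the same bound holds in expectation. The kernel $q_s(x,z)$ is symmetric, so (4) gives
$$\mathbf E\Big[\mathbf 1\{0\text{ regular}\}\sum_zG_t(z)^2\Big]\le C_Mt^{2/3+C\varepsilon}.$$
Finally,
$$2d\sum_zG_t(z)^2\ge\sum_{s,s'<t}q_{s+s'}\ge t^2q_{2t}/2 .$$
Since $M$ is arbitrary, $q_{2t}\le t^{-4/3+o(1)}$ almost surely.

### Step 3. Lower bound in (a), and (b)

Take $t=\lfloor n^{\beta/2-8\varepsilon}\rfloor$ and put $\xi(z)=P_z(\max_{s\le t}|X_s-z|>2R)$. Let $\phi$ be as in Lemma 10, and let $A=\{\phi\ge1/2\}$.

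Decompose at the last visit to $A$ before the walk leaves $B_R$, and use stationarity of the degree measure. This gives
$$\sum_{z\in A}\deg(z)\,P_z(X\text{ leaves }B_R\text{ by time }t)\le\frac{t}{R_{\rm eff}(A,\Gamma\setminus B_R)}\le4t\,\mathcal E_\Gamma(\phi).$$
By (4), (12) and Lemma 10,
$$\mathbf E\big[\xi(0)\,|\Gamma_r|\big]=\mathbf E\sum_{z\in\Gamma_r}\xi(z)\le2\,\mathbf EZ_r+4t\,\mathbf E\mathcal E_\Gamma(\phi)\le r^4n^{-\varepsilon+o(1)}.$$
By (5), $\mathbf E\xi(0)\le n^{-\varepsilon+o(1)}$. This proves the upper bound in (b).

It also shows that almost surely $P_0(X_t\in B_{2R})\ge1/2$ for all large dyadic $n$. Then (15) and (5) give the lower bound in (a).

For the lower bound in (b), apply (15) with $L=t^{1/\beta-\varepsilon}$. By (a) and (5), $P_0(X_t\in B_L)\le t^{-2\varepsilon+o(1)}$.

### Step 4. Part (d)

By Lemma 10 and (12), almost surely for all large dyadic $n$,
$$\phi(0)\ge\tfrac12,\qquad\mathcal E_\Gamma(\phi)\le n^{2-\beta/2+4\varepsilon}.$$
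Dirichlet's principle gives the lower bound in (d).

The resistance $\mathcal R=R_{\rm eff}(0,\Gamma\setminus B_L)$ is the mean number of visits to $0$ before leaving $B_L$, divided by $\deg0$. By the Markov property,
$$\mathcal R\le G_t(0)+P_0(X_t\in B_L)\,\mathcal R .$$
Take $t=\lceil L^{\beta+\varepsilon}\rceil$. The probability tends to zero by (15), and $G_t(0)\le t^{1-4/\beta+o(1)}$ by (a). This gives the upper bound.

### Step 5. Part (c)

Part (a) gives transience for $d=5$ and recurrence for $d\ge7$. Let $d=6$.

With probability at least $1-C/L$, the first $2n$ bushes all have height at most $Ln$. Each generation of a bush has bounded mean size. Two particles at tree distance $j$ are within lattice distance $3$ with probability at most $Cj^{-3}$. So, for $k<2n$, the mean of $N_k$ on this event is at most
$$C\sum_{i=0}^{2n}\ \sum_{a=0}^{Ln}\ \sum_{j\ge1}\ \sum_{a'\ge0}(i+a+j+a')^{-3}\le C\sum_{i=0}^{2n}\sum_{a=0}^{Ln}\frac1{1+i+a}\le CLn .$$
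By (13), the variables $n^{-2}\sum_{k\in J_n}\kappa(W_k)$ are tight.

Put $Y_n=\sum_{k\in J_n}\kappa(W_k)^{-1}$. By Cauchy–Schwarz and Lemma 5, $\mathbf P(Y_n<\delta)$ is small for small $\delta$, uniformly in large $n$. Thus $\mathbf P(Y_{2^j}\to0)=0$, and $\sum_jY_{2^j}=\infty$ almost surely.

All rays of $\mathcal T$ coalesce, so (6) gives
$$\sum_{S\ni u_0}m(S)=\mathbf E\Big[\sum_{\text{pasts }S\ni u_0}\kappa(S)^{-1}\Bigm|K\Big]=\infty .$$
Let $f=\sum m(S)\mathbf 1_S$, summed over any finite family of sets $S\ni u_0$. By (9),
$$\mathcal E_K(f)=\sum m(S)\hat f(S)\le\sqrt{f(u_0)\,\mathcal E_K(f)}.$$
So $f/f(u_0)$ has energy at most $1/f(u_0)$, which can be made arbitrarily small. Hence the network $K$ is recurrent.

For large $L$, let $f_L$ minimize the energy among functions equal to $1$ on the pieces visiting $0$ and to $0$ on the pieces not contained in $B_L$. By recurrence, $\mathcal E_K(f_L)\to0$. These energies are bounded by the total conductance at the pieces visiting $0$, which is $\mathbf E_\lambda$-integrable.

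Lemma 7(2) and dominated convergence now give finitely supported functions $\phi_L$ with $\phi_L(0)=1$ and $\mathcal E_\Gamma(\phi_L)\to0$. So $\Gamma$ is recurrent. ∎

## 7. Proof of Theorem 2

If $G$ is recurrent, then $\overline F=G$ and the result is standard. Assume that $G$ is transient.

We use [LPS, Theorem 1.5]: sampling a free spanning forest on each component of $\overline F$ gives a forest with the law of $F$, and each of these free forests is connected. The resampled forest therefore has the same induced components. So, given $\overline F$, the restriction of $F$ to a component $H$ has law $\mathsf{FSF}(H)$.

Let $\mathbf D_0(H)$ be the closure of the finitely supported functions in the Dirichlet space of $H$. We use three standard facts from [LP, Chapters 9–10].

- **(D1)** A pointwise limit of functions in $\mathbf D_0$ with bounded energies lies in $\mathbf D_0$.
- **(D2)** Consequently, $\mathbf D_0$ is closed under composition with Lipschitz maps fixing $0$. Also, a bounded function in $\mathbf D_0$ times a bounded function of finite energy lies in $\mathbf D_0$.
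- **(D3)** If, for every edge $e$, the free unit current between the endpoints of $e$ is the gradient of a function in $\mathbf D_0(H)$, then $\mathsf{FSF}(H)=\mathsf{WSF}(H)$.

Orient $F$ by Wilson's algorithm rooted at infinity [BLPS]. The oriented ray from a vertex $z$ is distributed as a loop-erased random walk, and rays in the same tree coalesce.

Fix an oriented edge $e=(a,b)$ of $G$. Work on the event $e\in\overline F$, and let $H$ be the component containing $e$. Let $\sigma_z\in\{-1,0,1\}$ be the signed number of times the ray from $z$ crosses $e$. Put
$$u(z)=E[\sigma_z\mid\overline F],\qquad h(z)=P_z(\text{simple random walk on }G\text{ hits }a).$$
If $\sigma_z\ne0$, the ray from $z$ visits $a$. Hence
$$E[u(z)^2]\le h(z).\tag{16}$$

**The function $u$ is the free voltage on $H$.** For an edge $(z,w)$ of $H$, the difference $\sigma_z-\sigma_w$ is the signed crossing of $e$ by the tree path from $z$ to $w$. On a finite graph, Kirchhoff's theorem and reciprocity identify its mean with the current along $(z,w)$ when a unit current flows from $a$ to $b$.

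This identity passes to the limit along an exhaustion of $H$. Indeed, the probability of each possible path converges, and the limits sum to one because $\mathsf{FSF}(H)$ is connected. So $u(z)-u(w)$ is the free unit current along $(z,w)$. In particular, $\mathcal E_H(u)\le1$.

**The function $u$ lies in $\mathbf D_0(H)$.** Recall that $h\in\mathbf D_0(G)$, and that $\mathcal E_G(h,f)=\mathcal E_G(h)f(a)$ for all $f\in\mathbf D_0(G)$. For $0<\delta<1$, put
$$\phi_\delta=\frac{(\log(h/\delta))_+}{\log(1/\delta)}.$$
By (D2), $\phi_\delta\in\mathbf D_0(G)$. Also $0\le\phi_\delta\le1$, $\phi_\delta(a)=1$, and $\phi_\delta\to1$ pointwise as $\delta\to0$. Define
$$Q_\delta=\sum_{\{z,w\}\in E(G)}\min\{u(z)^2,u(w)^2\}\,\big(\phi_\delta(z)-\phi_\delta(w)\big)^2 .$$
By (16) and the inequality $\min\{x,y\}\,|\log x-\log y|\le|x-y|$,
$$EQ_\delta\le\frac{\mathcal E_G(h,\phi_\delta)}{\log(1/\delta)}=\frac{\mathcal E_G(h)}{\log(1/\delta)}\longrightarrow0 .$$
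So $Q_\delta\to0$ almost surely along a subsequence.

The restriction of $\phi_\delta$ to $H$ lies in $\mathbf D_0(H)$. By (D2), so does $u\phi_\delta$. The product rule gives
$$\mathcal E_H(u\phi_\delta)\le2\,\mathcal E_H(u)+2Q_\delta .$$
By (D1), $u\in\mathbf D_0(H)$.

There are only countably many edges $e$, so (D3) applies almost surely to every component $H$. Therefore $\mathsf{WSF}(\overline F)=\mathsf{FSF}(\overline F)=\mathsf{WSF}(G)$. ∎

## References

[A] D. Aldous, Asymptotic fringe distributions for general families of random trees, *Ann. Appl. Probab.* 1 (1991).

[AL] D. Aldous and R. Lyons, Processes on unimodular random networks, *Electron. J. Probab.* 12 (2007).

[Ba] Z. Baran, Intersections of branching random walks on $\mathbb Z^8$, arXiv:2410.13834.

[BK] M. Barlow and T. Kumagai, Random walk on the incipient infinite cluster on trees, *Illinois J. Math.* 50 (2006).

[BCF] G. Ben Arous, M. Cabezas and A. Fribergh, Scaling limit for the ant in a simple labyrinth, arXiv:1609.03980.

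[BGL] I. Benjamini, O. Gurel-Gurevich and R. Lyons, Recurrence of random walk traces, *Ann. Probab.* 35 (2007).

[BLPS] I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Uniform spanning forests, *Ann. Probab.* 29 (2001).

[JN] A. Járai and A. Nachmias, Electrical resistance of the low dimensional critical branching random walk, arXiv:1305.1092.

[K] H. Kesten, Subdiffusive behavior of random walk on a random cluster, *Ann. Inst. H. Poincaré Probab. Statist.* 22 (1986).

[LLP] X. Li, R. Liu and Y. Peres, Random walk on an induced component of the uniform spanning forest, arXiv:2611.34095.

[LP] R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[LPS] R. Lyons, Y. Peres and X. Sun, Induced graphs of uniform spanning forests, arXiv:1812.03127.
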